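\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Lattice Points in Almost Every Rotation of a Rough Convex Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the lattice point remainder of any planar convex domain, dilated by $R$, is $O(R^{13/20+\epsilon})$ for almost every rotation, uniformly over all translations. Nothing is assumed about smoothness or curvature. In this generality the previous exponent was $2/3$. The proof is a high/low argument on the space of lattices.
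\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $K\subset\R^2$ be a convex body, that is, a compact convex set with non-empty interior. Let $\rho_\theta$ be the rotation by the angle $\theta$, and put $L_\theta:=\rho_\theta\Z^2$. We study the remainder
\[
D_K(R,\theta,x):=\#\big(L_\theta\cap(RK+x)\big)-R^2|K|,\qquad \Delta_K(R,\theta):=\sup_{x\in\R^2}|D_K(R,\theta,x)|.
\]
Rotating the lattice is of course the same as rotating $K$.

When $\partial K$ is $C^2$ with positive curvature, van der Corput's classical theorem bounds the remainder by $O(R^{2/3})$. Jarn\'ik \cite{Ja} showed that the exponent cannot be lowered for this class of curves. With more derivatives one can do better. Iwaniec and Mozzochi \cite{IM} reached $7/11$ for the disc, and Huxley \cite{Hu} reached $131/208$ for smooth ovals. See \cite{LY,CGZZ} for recent progress on the disc.

Without curvature the remainder can have order $R$, but only for exceptional orientations. This observation goes back to Randol \cite{Ra} and Colin de Verdi\`ere \cite{CdV}. Its most general planar form is due to Brandolini, Colzani, Iosevich, Podkorytov and Travaglini, who in fact lose only a logarithmic factor.

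\begin{ltheorem}[\cite{BCIPT}]\label{thm:A}
For every convex body $K\subset \R^2$ and almost every $\theta$, we have $D_K(R,\theta,0)=O(R^{2/3+\epsilon})$ for all $\epsilon>0$.
\end{ltheorem}

Jarn\'ik's curves are tailored to one orientation of the lattice, so it is natural to ask whether a typical rotation gives an exponent below $2/3$. For domains of finite type this was studied by M\"uller--Nowak \cite{MN} and Iosevich \cite{Io}. Guo obtained a saving which does not depend on the domain.

\begin{ltheorem}[\cite{Guo1,Guo2}]\label{thm:B}
There is an absolute constant $\zeta_0>0$ such that, if $\partial K$ is $C^\infty$ and $0$ is an interior point of $K$, then $D_K(R,\theta,0)=O(R^{2/3-\zeta_0})$ for almost every $\theta$.
\end{ltheorem}

Guo's value of $\zeta_0$ is smaller than $10^{-3}$. A recent account of the subject is \cite{Sch}. These improvements all rest on exponential sum estimates which use higher derivatives of the boundary. To our knowledge it has remained open whether the exponent in Theorem \ref{thm:A} can be lowered for all convex bodies, or even for all $C^2$ ovals.

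\subsection{Main result}
We show that it can.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is a constant $C_\epsilon$ such that, for all convex bodies $K\subseteq B(0,1)$ and all $T\geq1$,
\begin{equation}\label{eq:main}
\int_0^{2\pi}\sup_{0<R\leq T}\Delta_K(R,\theta)\,d\theta\leq C_\epsilon T^{13/20+\epsilon}.
\end{equation}
Consequently, for every convex body $K\subset\R^2$ and almost every $\theta$,
\[
\Delta_K(R,\theta)=O_{K,\theta,\epsilon}(R^{13/20+\epsilon})\quad\text{for all }R\geq1\text{ and }\epsilon>0.
\]
\end{theorem}

Since $13/20=2/3-1/60$, this improves Theorem \ref{thm:B} even for smooth boundaries. For a single dilation the same argument gives more.

\begin{theorem}\label{thm:fixed}
For all $\epsilon>0$, all convex bodies $K\subseteq B(0,1)$ and all $R\geq1$,
\[
\int_0^{2\pi}\Delta_K(R,\theta)\,d\theta\leq C_\epsilon R^{7/11+\epsilon}.
\]
\end{theorem}

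\begin{remark}
When $K$ is a disc, $\Delta_K$ does not depend on $\theta$, and Theorem \ref{thm:fixed} returns the exponent of \cite{IM}. We do not claim that either of our exponents is optimal. The exponent $1/2$ in either theorem would contain Hardy's conjecture on the circle problem.
\end{remark}

\subsection{Motivation}
A related result is Roy's uniform decoupling theorem for convex curves \cite{Roy}. He observed that the high/low method of Guth--Maldague--Wang \cite{GMW} needs no regularity of the curve. One cuts the curve into arcs on which length times turning is controlled, as Seeger and Ziesler did \cite{SZ}. One then pigeonholes the lengths, rescales the arcs into a uniform class, and splits the square function into a low part and a high part with small overlap.

We treat the arcs as he does, and our splitting is analogous to his, although we do not use the decoupling inequality itself. Each rescaled arc gives an exponential sum over a lattice, and we expand its squared modulus as a function of the shears of that lattice. The low part is the mean over shears. In the high part, the overlap of the frequencies is bounded by the divisor function.

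The passage to short arcs, followed by a count of matrices in $SL_2(\Z)$, is modelled on the method of Bombieri--Iwaniec \cite{BI} and Iwaniec--Mozzochi \cite{IM}. Lemma \ref{lem:spacing} plays the role of their second spacing estimate. Averages over shears of planar lattices appear in \cite{Schm,Ke}.

\subsection{Features of the low-regularity problem}

\subsubsection*{No common model}
The method of \cite{IM} compares different arcs by approximating each of them by a parabola. Short arcs of a rough curve need not resemble one another. We therefore compare each arc only with itself, as seen from different orientations of the lattice.

\subsubsection*{The supremum over dilations}
In Theorem \ref{thm:main} the worst dilation depends on $\theta$. We must show that the rescaled lattices are well spread even when $\theta$ is confined to an arbitrary small set. This is the content of \eqref{eq:spacing1}, and it accounts for the gap between $7/11$ and $13/20$.

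\subsubsection*{Varying lengths}
Flat parts of the boundary produce long arcs which occupy few directions. To gain from their small number, we estimate the high part in $L^2$ and the low part in $L^1$.

\subsection{Notation}
We write $e(t):=e^{2\pi it}$ and $\widehat f(\xi):=\int f(y)e(-\xi\cdot y)\,dy$. The notation $A\lesssim B$ means $A\leq CB$ with $C$ independent of $K$ and of all scales. The notation $A\lessapprox B$ means $A\leq C_\epsilon T^\epsilon B$ for every $\epsilon>0$. We take $T$ large, since the theorems are trivial for bounded $T$. The norm $\|a\|_{BV}$ is the supremum of $|a|$ plus the total variation of $a$.

Two elementary facts are used repeatedly. The first is the first derivative test: if $\Phi$ is Lipschitz on an interval, $\Phi'$ is monotone and $|\Phi'|\geq\lambda$, then
\begin{equation}\label{eq:vdc}
\Big|\int a\,e(\Phi)\Big|\lesssim\lambda^{-1}\|a\|_{BV}.
\end{equation}
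The second follows from Pick's formula. If a convex set of area $A$ contains three non-collinear points of a lattice of covolume one, then it contains at most $2A+2$ points of that lattice.

\section{Preliminaries}

\subsection{A reduction to one frequency scale}
For a lattice $L$ and a rapidly decreasing function $f$, put
\[
\cS f(L):=\sup_{x\in\R^2}\Big|\sum_{n\in L}f(n)e(n\cdot x)\Big|.
\]
This quantity is unchanged when $f$ is modulated. It does not increase when $f$ is multiplied by the Fourier transform of a probability measure. Also $\cS(f\circ g)(L)=\cS f(gL)$ for $g\in SL_2(\R)$.

Fix a smooth function $\eta$, supported in $\{1/2\leq|\xi|\leq2\}$, with $\sum_{N=1,2,4,\dots}\eta(\xi/N)=1$ for $|\xi|\geq1$. Let $F_{N,R}(\xi):=\eta(\xi/N)\widehat{1_{RK}}(\xi)$.

\begin{prop}\label{prop:N}
Let $K\subseteq B(0,2)$ be a convex body and let $1\leq N\leq T^{3/8}$. Then
\begin{align}
\int_0^{2\pi}\sup_{T\leq R\leq2T}\cS F_{N,R}(L_\theta)\,d\theta&\lessapprox T^{1/2}(TN)^{1/9},\tag{I}\\
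\int_0^{2\pi}\cS F_{N,T}(L_\theta)\,d\theta&\lessapprox T^{1/2}(TN)^{1/10}.\tag{II}
\end{align}
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:fixed}, given Proposition \ref{prop:N}]
Let $1\leq N_0\leq T^{4/11}$. Let $\phi$ be a standard mollifier supported in $B(0,1/N_0)$. Let $K_+$ and $K_-$ be the outer and inner parallel sets of $K$ at distance $(TN_0)^{-1}$. Both are convex, and for $T\leq R\leq 2T$ we have
\[
1_{RK_-}*\phi\leq1_{RK}\leq1_{RK_+}*\phi,\qquad R^2|K_+\setminus K_-|\lesssim T/N_0.
\]
The lattice $L_\theta$ is self-dual. Poisson summation and the rapid decay of $\widehat\phi$ therefore give
\[
\Delta_K(R,\theta)\lesssim_\epsilon\frac T{N_0}+\sum_\pm\sum_{N\leq N_0T^\epsilon}\cS F^\pm_{N,R}(L_\theta),
\]
where $F^\pm_{N,R}$ is formed with $K_\pm$. If $K_-$ has no interior, its terms vanish.

Taking $N_0=T^{7/20}$ in (I) and summing over dyadic $T$ proves \eqref{eq:main}. Taking $N_0=T^{4/11}$ in (II) proves Theorem \ref{thm:fixed}. Finally, \eqref{eq:main} shows that $\sum_k2^{-k(13/20+2\epsilon)}\sup_{R\leq2^k}\Delta_K(R,\theta)$ is integrable in $\theta$, hence finite almost everywhere. A general $K$ is reduced to this case by a dilation.
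\end{proof}

The two parts of Proposition \ref{prop:N} will be proved together. Set
\[
\sigma:=\begin{cases}(TN)^{-4/9}&\text{in case (I)},\\(TN)^{-2/5}&\text{in case (II)},\end{cases}\qquad Y:=TN\sigma^2.
\]
In both cases the desired bound is $T^{1/2}\sigma^{-1/4}$. We record that
\begin{equation}\label{eq:Y}
Y^2=\sigma^{-1/2}\ \text{in case (I)},\qquad Y=\sigma^{-1/2}\ \text{in case (II)}.
\end{equation}
Since $N\leq T^{3/8}$, we also have
\begin{equation}\label{eq:sigma}
T^{-2/3}\leq\sigma\leq T^{-2/5},\qquad 1\leq Y\leq T,\qquad Y\geq N^2\sigma.
\end{equation}

\subsection{A partition of the boundary}
Parametrise $\partial K$ counterclockwise by arclength as $y(t)$, where $0\leq t\leq\ell\leq4\pi$. Outside a countable set, the outer normal is $(\cos\vartheta(t),\sin\vartheta(t))$. The function $\vartheta$ is non-decreasing, and its total increase is at most $2\pi$.

\begin{lemma}\label{lem:partition}
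There is a partition $\J$ of $[0,\ell]$ into intervals $J$, with angles $\vartheta_J$ and widths $s_J\in\{\sigma,\sigma/2,\sigma/4,\dots\}$, such that the following hold. Here $\J_s:=\{J\in\J:s_J=s\}$.
\begin{enumerate}
\item[(P1)] We have $s_J\gtrsim\sigma^2$ and $|J|\leq\sigma^2/s_J$, and $0\leq\vartheta(t)-\vartheta_J\leq2s_J$ in the interior of $J$.
\item[(P2)] The angles $\vartheta_J$ with $J\in\J_s$ are $s$-separated and lie in an interval of length $2\pi$.
\item[(P3)] We have $\#\J_s\lesssim s/\sigma^2$. In particular $\#\J\lesssim\sigma^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_0:=0$. Given $t_i<\ell$, let $t_{i+1}$ be the largest $t\in(t_i,\ell]$ such that
\[
\vartheta(t-)-\vartheta(t_i+)\leq\min\{\sigma,\sigma^2/(t-t_i)\}.
\]
For $J=[t_i,t_{i+1}]$ put $\vartheta_J:=\vartheta(t_i+)$, and choose $s_J$ with $s_J\leq\min\{\sigma,\sigma^2/|J|\}<2s_J$. This gives (P1).

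If $t_{i+1}<\ell$, then maximality gives $\vartheta(t_{i+1}+)-\vartheta(t_i+)\geq s_J$. Hence the process stops, and (P2) holds. For $s=\sigma$, (P3) follows from (P2). For $s<\sigma$, each $J\in\J_s$ has $|J|>\sigma^2/(2s)$, and (P3) follows again.
\end{proof}

\subsection{Rescaling the arcs}
The following class is independent of $K$.

\begin{definition}[Model families]
Let $M>0$ and $P:=Y/M$. A \emph{model family at scale $M$} is a family of functions
\[
f_r(\zeta)=\frac1M\,\chi\Big(\frac\zeta M\Big)\int_0^Pa(\tau)\,e\big(-r(\zeta_1h(\tau)+\zeta_2\tau)\big)\,d\tau,\qquad1\leq r\leq2,
\]
with the following properties. The function $h$ is concave, with $h(0)=0$ and $|h'|\leq3$. We have $\|a\|_{BV}\lesssim1$. The function $\chi$ is smooth, is supported in $\{1/4\leq|\zeta_1|\leq2,\ |\zeta_2|\leq20\}$, and satisfies $|\partial^\alpha\chi|\lesssim_\alpha1$.
\end{definition}

Each $f_r$ is thus supported in $\{M/4\leq|\zeta|\leq21M\}$. For $J\in\J_s$ define
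\[
g_J:=\begin{pmatrix}s^{1/2}&0\\0&s^{-1/2}\end{pmatrix}\rho_{-\vartheta_J},\qquad M_s:=Ns^{1/2}.
\]

\begin{lemma}\label{lem:rescale}
For each $J\in\J$ there are two model families $f^{J,1}_r,f^{J,2}_r$ at scale $M_{s_J}$ such that
\[
\cS F_{N,rT}(L_\theta)\leq2\sum_{k=1,2}\sum_{J\in\J}\cS f_r^{J,k}(g_JL_\theta)+\mathcal E(\theta)\qquad(1\leq r\leq2),
\]
where $\mathcal E$ does not depend on $r$ and $\int_0^{2\pi}\mathcal E\lessapprox\sigma^{-1}$.
\end{lemma}

\begin{proof}
Let $R=rT$. The divergence theorem gives
\[
F_{N,R}(\xi)=\sum_{k=1,2}\sum_{J\in\J}\frac RN\,\eta_k\Big(\frac\xi N\Big)\int_Ja_k(t)\,e(-R\xi\cdot y(t))\,dt,
\]
where $\eta_k(\xi)=i\xi_k\eta(\xi)/(2\pi|\xi|^2)$, $a_1=\cos\vartheta$ and $a_2=\sin\vartheta$.

Fix $k$ and $J\in\J_s$, and write $\xi':=\rho_{-\vartheta_J}\xi$. Let $\chi_0$ be a smooth cutoff which equals $1$ on $[-10,10]$ and is supported in $[-20,20]$. Split the $(k,J)$ term using $\chi_0(\xi_2'/(sN))$ and its complement.

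On the complementary piece, $d:=|\sin(\arg\xi-\vartheta_J)|$ is at least $5s$. By (P1), the derivative of the phase has size $\gtrsim TNd$ on $J$, and it is monotone on each of $O(1)$ subintervals. So \eqref{eq:vdc} bounds this piece by $O(N^{-2}d^{-1})$. Summing this bound over the $O(N^2)$ relevant points of $L_\theta$ and integrating in $\theta$ gives $O(\log T)$. These pieces make up $\mathcal E$, and (P3) gives the stated estimate.

In the main piece put $\zeta=g_J\xi$ and $M=M_s$. Let $t_J$ be the left endpoint of $J$, and define $h$ and $\tau$ by
\[
(h(\tau),\tau)=T\,g_J^{-\mathsf T}\big(y(t)-y(t_J)\big).
\]
With $\vartheta':=\vartheta(t)-\vartheta_J\in[0,2s]$, we have
\[
d\tau=Ts^{1/2}\cos\vartheta'\,dt,\qquad h'(\tau)=-s^{-1}\tan\vartheta',\qquad0\leq\tau\leq T\sigma^2s^{-1/2}=Y/M.
\]
Thus $h$ is concave with $|h'|\leq3$. Put $a:=a_k/\cos\vartheta'$. Extend $a$ by zero, and $h$ linearly, to $[0,Y/M]$.

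Since $\xi'/N=(\zeta_1/M,s\zeta_2/M)$, the product of the two cutoffs has the required form $\chi(\zeta/M)$. Hence the main piece equals $r\,e(-R\xi\cdot y(t_J))f^{J,k}_r(g_J\xi)$ for a model family $f_r^{J,k}$. The modulation does not affect $\cS$.
\end{proof}

\subsection{Properties of model families}
The first property is a form of the familiar maximal estimate for the Fourier transform of a convex curve; compare \cite{BCIPT}.

\begin{lemma}\label{lem:majorant}
Every model family has a majorant $f^*\geq\sup_r|f_r|$ which is even, is homogeneous of degree zero, and satisfies
\begin{equation}\label{eq:fstar}
\int_{S^1}(f^*)^2\lessapprox YM^{-4}.
\end{equation}
If $J\in\J_s$ and $M=M_s$, then also
\begin{equation}\label{eq:trivial}
\int_0^{2\pi}\sup_r\cS f_r(g_JL_\theta)\,d\theta\lessapprox Y^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu$ be the image of Lebesgue measure on $[0,P]$ under $-h'$, and put
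\[
\Lambda(p):=\inf_{\delta>0}\Big(\mu([p-\delta,p+\delta])+\frac1{M\delta}\Big)\leq P.
\]
By \eqref{eq:vdc}, we may take $f^*(\zeta)=CM^{-1}\Lambda(p)1_{|p|\leq80}$, where $p=\zeta_2/\zeta_1$.

Suppose $\Lambda(p)>\lambda$ and let $\delta=2/(M\lambda)$. Then $\mu([p-\delta,p+\delta])>\lambda/2$. Fubini's theorem and Chebyshev's inequality give $|\{\Lambda>\lambda\}|\lesssim P/(M\lambda^2)$. Integrating over $\lambda\leq P$, we find
\[
\int_{-80}^{80}\Lambda^2\lesssim\frac PM\log(2+Y),
\]
which proves \eqref{eq:fstar}.

In \eqref{eq:trivial} only the $O(N^2)$ points $n\in\Z^2$ with $|n|\lesssim N$ contribute. At $\zeta=g_J\rho_\theta n$ we have $p=s^{-1}\tan(\arg n+\theta-\vartheta_J)$. So the integral is
\[
\lesssim N^2sM^{-1}\int_{-80}^{80}\Lambda\lessapprox M(P/M)^{1/2}=Y^{1/2}.\qedhere
\]
\end{proof}

The second property says that $\cS f_r(L)$ is locally constant at scale $1/Y$. Let $G:=SL_2(\R)$ and
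\[
\B:=\{\exp Z: Z\in\mathfrak{sl}_2(\R),\ \|Z\|\leq c_0/Y\},
\]
where $c_0$ is a small absolute constant. The Haar measure of $\B$ is comparable to $Y^{-3}$.

\begin{lemma}\label{lem:constancy}
Given a model family $f_r$, there are $O(1)$ model families $f_{\alpha,r}$ at the same scale with the following property. For every lattice $L$ and every interval $H\subseteq[1,2]$ of length comparable to $1/Y$,
\[
\sup_{r\in H}\cS f_r(L)\lesssim\sum_\alpha\frac1{|H||\B|}\int_H\int_\B\cS f_{\alpha,r}(bL)\,db\,dr.
\]
\end{lemma}

\begin{proof}
Fix $x$. Apply the Sobolev embedding $W^{4,1}\subset L^\infty$ on the four-dimensional set $\B\times H$, rescaled to unit size, to the function
\[
(b,r)\mapsto\sum_{n\in L}f_r(bn)e(n\cdot x).
\]
In the variable $b$ we use right-invariant vector fields. Each rescaled derivative replaces $f_r$ by $Y^{-1}(Z\zeta)\cdot\nabla f_r$, for some $Z$ in a fixed basis of $\mathfrak{sl}_2(\R)$, or by $Y^{-1}\partial_rf_r$.

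A derivative which falls on $\chi$ produces another admissible cutoff. A derivative which falls on the phase produces factors $\zeta_i/M$ together with $\tau/P$ or $h(\tau)/P$, because $Y=MP$. These can be absorbed into $\chi$ and $a$. So all derivatives of order at most four are linear combinations of $O(1)$ model families, with bounded coefficients. Finally $n\cdot x=bn\cdot b^{-\mathsf T}x$, so the resulting sums are at most $\cS f_{\alpha,r}(bL)$.
\end{proof}

\section{High/low decomposition}
Throughout this section $f=f_r$ is one member of a model family at a scale $1\leq M\leq T$.

\subsection{The space of lattices}
Let $\Gamma:=SL_2(\Z)$, and let $X:=G/\Gamma$ be the space of lattices of covolume one. For $u\neq0$ put $u^\perp:=(-u_2,u_1)$ and $u^*:=u^\perp/|u|^2$. The lattices in which $u$ is a primitive vector are exactly
\[
L_{u,t}:=\Z u+\Z(u^*+tu),\qquad t\in\R/\Z.
\]
We normalise Haar measure to be $du\,dt$ in the coordinates $(u\mid u^*+tu)$ on $G$. Unfolding gives, for $\Psi\geq0$,
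\begin{equation}\label{eq:unfold}
\int_X\sum_{u\in L\ \mathrm{primitive}}\Psi(u,L)\,dL=\int_{\R^2}\int_0^1\Psi(u,L_{u,t})\,dt\,du.
\end{equation}
In particular $\int_X\sum_{v\in L\setminus\{0\}}\Psi(v)\,dL=\frac{\pi^2}6\int\Psi$, which is Siegel's formula \cite{Si}. Let $X_T$ be the set of lattices with no non-zero vector shorter than $1/T$.

\subsection{The decomposition}
We expand the square:
\[
\Big|\sum_{n\in L}f(n)e(n\cdot x)\Big|^2=\sum_{v\in L}A_v\,e(v\cdot x),\qquad A_v:=\sum_{n\in L}p_v(n),\qquad p_v(\zeta):=f(\zeta+v)\overline{f(\zeta)}.
\]
Only vectors with $|v|\leq42M$ contribute.

For $v\neq0$ write $v=\kappa u$, with $u$ primitive and $\kappa\geq1$, and write $L=L_{u,t}$. Poisson summation along the lines parallel to $u$ gives
\[
A_v=\sum_{j,l\in\Z}c_{j,l}\,e(jlt),\qquad c_{j,l}:=\int_\R p_v(ju^*+\tau u)\,e(-l\tau)\,d\tau.
\]
The coefficients $c_{j,l}$ depend on $u$ and $\kappa$, but not on $t$.

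\begin{definition}[High and low parts]
Let $A_v^\hi$ be the sum of the terms with $jl\neq0$, and let $A_v^\lo:=A_v-A_v^\hi$. Put
\[
Q^\hi(L):=\sum_{v\neq0}|A^\hi_v|,\qquad Q^\lo(L):=A_0+\sum_{v\neq0}|A_v^\lo|.
\]
\end{definition}

By construction,
\begin{equation}\label{eq:hilo}
\cS f\leq(Q^\hi)^{1/2}+(Q^\lo)^{1/2}.
\end{equation}

\begin{lemma}[High Lemma]\label{lem:high}
We have $\|Q^\hi\|_{L^2(X)}\lessapprox Y/M$.
\end{lemma}

\begin{lemma}[Low Lemma]\label{lem:low}
We have $\|Q^\lo\|_{L^1(X_T)}\lessapprox Y/M^2+Y^{1/2}$.
\end{lemma}

For comparison, \eqref{eq:trivial} corresponds to the bound $Y$ for $(\cS f)^2$. So the High Lemma saves a factor $M$. In both proofs we write $E:=Y/M^2=P/M$.

\begin{proof}[Proof of the High Lemma]
Suppose $c_{j,l}\neq0$ with $j\neq0$. Then the line $ju^*+\R u$ meets $B(0,21M)$, so $1\leq|j|\leq21M|u|$.

It follows that $\#(L\cap B(0,42M))\lesssim M^2$ whenever $Q^\hi(L)\neq0$. Indeed, these lattice points either span the plane, or are all multiples of a vector $u$ with $|u|\geq(21M)^{-1}$. By Cauchy--Schwarz it suffices to prove
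\begin{equation}\label{eq:highgoal}
\int_X\sum_{v\neq0}|A_v^\hi|^2\,dL\lessapprox E^2.
\end{equation}

\medskip\noindent\underline{Orthogonality.}
The derivatives of $f$ of order $k$ are $O_k(T^{k+1})$. Integration by parts gives $|c_{j,l}|\lesssim_kT^4(T^2/|l|)^k$ for $jl\neq0$. So the terms with $|l|>T^3$ contribute $O(T^{-100})$ to \eqref{eq:highgoal}, and we discard them.

Among the remaining terms, each frequency $jl$ occurs $\lessapprox1$ times, by the divisor bound. Hence
\[
\int_0^1|A_v^\hi|^2\,dt\lessapprox\sum_{j\neq0}\sum_l|c_{j,l}|^2\lesssim\frac M{|u|}\sum_{j\neq0}\int_\R|p_v(ju^*+\tau u)|^2\,d\tau.
\]
The last step uses Parseval's identity and Cauchy--Schwarz, since each line meets the support of $p_v$ in a $\tau$-interval of length $O(M/|u|)$.

\medskip\noindent\underline{Integration in $u$.}
Apply \eqref{eq:unfold} for each $\kappa$. Put $\zeta=ju^*+\tau u$ and $\zeta'=\zeta+\kappa u$. With $\boldsymbol\delta$ the Dirac measure,
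\[
\frac M{|u|}\,d\tau\,du=\frac M{|u|}\,\boldsymbol\delta\big(\det(u,\zeta)-j\big)\,d\zeta\,du=\frac M{|\zeta-\zeta'|}\,\boldsymbol\delta\big(\det(\zeta',\zeta)-\kappa j\big)\,d\zeta\,d\zeta'.
\]
Each non-zero integer $k=O(M^2)$ has $\lessapprox1$ representations as $\kappa j$. So the left side of \eqref{eq:highgoal} is
\begin{equation}\label{eq:highint}
\lessapprox\sum_{k\neq0}\iint\frac M{|\zeta-\zeta'|}\,f^*(\zeta)^2f^*(\zeta')^2\,\boldsymbol\delta\big(\det(\zeta',\zeta)-k\big)\,d\zeta\,d\zeta',
\end{equation}
where $|\zeta|$ and $|\zeta'|$ range over $[M/4,21M]$.

Write $\zeta=\lambda\omega$ and $\zeta'=\lambda'\omega'$ in polar coordinates, and let $d:=|\det(\omega',\omega)|$. Since $|k|\geq1$, we have $|\zeta-\zeta'|\gtrsim|\lambda-\lambda'|+M^{-1}$. For fixed $\omega,\omega',k$, the constraint forces $\lambda'=|k|/(\lambda d)$. Then $\lambda-\lambda'$ has derivative at least $1$ in $\lambda$. The radial integral is therefore
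\[
\lesssim\frac{M^2}d\int\frac{d\lambda}{|\lambda-\lambda'|+M^{-1}}\lessapprox\frac{M^2}d.
\]
Only $O(M^2d)$ non-zero values of $k$ occur. Thus \eqref{eq:highint} is $\lessapprox M^4\big(\int_{S^1}(f^*)^2\big)^2\lessapprox E^2$, by \eqref{eq:fstar}.
\end{proof}

\begin{proof}[Proof of the Low Lemma]
Write $f=\widehat\varphi$. Then $\varphi=M^{-1}\nu*(M^2\check\chi(M\cdot))$, where $\nu$ is the image of $a(\tau)\,d\tau$ under $\tau\mapsto r(h(\tau),\tau)$. The measure $|\nu|$ has total mass $O(P)$, and gives mass $O(\lambda)$ to every disc of radius $\lambda$. Therefore
\begin{equation}\label{eq:phi}
\|\varphi\|_\infty\lesssim1,\qquad\|\varphi\|_1\lesssim E,\qquad\int_{B(y,\lambda)}|\varphi|\lesssim\lambda/M.
\end{equation}
Siegel's formula gives $\int_XA_0\lesssim\|\varphi\|_2^2\lesssim E$.

For $v=\kappa u\neq0$ we have $A_v^\lo=\sum_lc_{0,l}-c_{0,0}+\sum_jc_{j,0}$. Poisson summation in $l$ and in $j$ turns this into
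\begin{equation}\label{eq:lowsplit}
A_v^\lo=\Big(\sum_{k\in\Z}p_v(ku)-\int_\R p_v(\tau u)\,d\tau\Big)+\widehat{p_v}(0)+\sum_{k\neq0}\widehat{p_v}(ku^\perp).
\end{equation}
On $X_T$ we have $1/T\leq|u|\leq42M$, and for each $u$ there are $O(M/|u|)$ values of $\kappa$. We treat the three terms in turn.

The first term is $O(M|u|^{-1}f^*(u)^2)$. By \eqref{eq:unfold} and \eqref{eq:fstar}, its contribution is
\[
\lesssim\int_{1/T\leq|u|\leq42M}\frac{M^2}{|u|^2}f^*(u)^2\,du\lessapprox E.
\]

The second term is the Fourier transform of $|\varphi|^2$ at $v$. By Siegel's formula, Cauchy--Schwarz, Plancherel's theorem and \eqref{eq:phi}, its contribution is $\lesssim M\|\varphi\|_4^2\lesssim ME^{1/2}=Y^{1/2}$.

For the third term, Plancherel's theorem gives
\[
|\widehat{p_v}(m)|\leq\Phi(m):=\int|\varphi(y)||\varphi(y+m)|\,dy.
\]
By \eqref{eq:unfold} and the substitution $m=ku^\perp$, the contribution is
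\[
\lesssim\sum_{k\neq0}\int_{|u|\geq1/T}\frac M{|u|}\Phi(ku^\perp)\,du\lesssim M\int_{\R^2}\frac{\Phi(m)}{|m|}\log(2+T|m|)\,dm.
\]
From \eqref{eq:phi} we get $\int_{|m|\leq\lambda}\Phi\lesssim E\min\{\lambda^2,\lambda/M,E\}$. Summing over dyadic annuli shows that the last integral is $\lessapprox E/M$. This completes the proof.
\end{proof}

\section{The distribution of the rescaled lattices}
The High and Low Lemmas are averages over $X$, whereas we may only average over rotations. This section compares the two averages.

Let $\Theta\subseteq\R/2\pi\Z$ be measurable, and let $J\in\J$. Define a function $w_{J,\Theta}$ on $X$ by
\[
w_{J,\Theta}(g\Gamma):=\frac1{|\B|}\sum_{\gamma\in\Gamma}\int_\Theta1_\B\big(g\gamma\rho_{-\theta}g_J^{-1}\big)\,d\theta.
\]
By unfolding, for every $\Psi\geq0$ we have
\begin{equation}\label{eq:w}
\int_X\Psi\,w_{J,\Theta}=\frac1{|\B|}\int_\Theta\int_\B\Psi(bg_JL_\theta)\,db\,d\theta.
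\end{equation}
In particular $\|w_{J,\Theta}\|_1=|\Theta|$. Non-zero vectors of $bg_JL_\theta$ have length $\gtrsim s_J^{1/2}\gtrsim\sigma$. So $w_{J,\Theta}$ is supported in $X_T$, by \eqref{eq:sigma}.

\begin{lemma}[Spacing Lemma]\label{lem:spacing}
For each $s$ and each $\Theta$,
\begin{align}
\sum_{J\in\J_s}\|w_{J,\Theta}\|_2^2&\lessapprox s^{-1}|\Theta|^2+Y^3|\Theta|,\label{eq:spacing1}\\
\sum_{J\in\J_s}\|w_{J,\Theta}\|_2^2&\lessapprox(s^{-1}+Y^2)|\Theta|.\label{eq:spacing2}
\end{align}
\end{lemma}

We shall describe elements of $\Gamma$ by pairs of Gaussian integers, as is customary in the hyperbolic circle problem. Since all terms are non-negative, the divisor bound lets us forget one of the two. What remains is a count of lattice points in a strip.

\begin{proof}
\underline{Step 1: Reduction to a sum over $\Gamma$.}
Taking $\Psi=w_{J,\Theta}$ in \eqref{eq:w} gives
\[
\|w_{J,\Theta}\|_2^2\lesssim Y^3\sum_{\gamma\in\Gamma}\iint_{\Theta^2}1_{\B^{-1}\B}\big(g_J\rho_\theta\gamma\rho_{-\theta'}g_J^{-1}\big)\,d\theta\,d\theta'.
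\]
Let $\mathcal B$ be the set of $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G$ with
\[
|a-1|,\,|d-1|\leq\frac1{2Y},\qquad|b|\leq\frac1{2sY},\qquad|c|\leq\frac s{2Y}.
\]
Changing $\vartheta_J$ by at most $s$ multiplies $g_J$ on the left by a bounded matrix. Hence, if $c_0$ is small enough, the integrand above vanishes unless
\[
\rho_{\theta-\psi}\,\gamma\,\rho_{\psi-\theta'}\in\mathcal B\quad\text{for all }\psi\in[\vartheta_J,\vartheta_J+s].
\]
By (P2), these intervals have bounded overlap modulo $2\pi$. We average over $\psi$ and sum over $J$ to obtain
\begin{equation}\label{eq:mgamma}
\sum_{J\in\J_s}\|w_{J,\Theta}\|_2^2\lesssim\frac{Y^3}s\sum_{\gamma\in\Gamma}\iint_{\Theta^2}m_\gamma(\theta-\theta')\,d\theta\,d\theta',
\end{equation}
where $m_\gamma(\beta):=|\{\alpha\in\R/2\pi\Z:\rho_{\alpha+\beta}\gamma\rho_{-\alpha}\in\mathcal B\}|$.

\medskip\noindent\underline{Step 2: One matrix.}
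To $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G$ we attach the complex numbers
\[
z:=(a+d)+i(c-b),\qquad z':=(a-d)+i(c+b).
\]
The matrix acts on $\mathbb C$ as $\zeta\mapsto\frac12(z\zeta+z'\bar\zeta)$, and $|z|^2-|z'|^2=4$. For $\gamma\in\Gamma$, both $z$ and $z'$ are Gaussian integers, and together they determine $\gamma$.

The pair attached to $\rho_{\alpha+\beta}\gamma\rho_{-\alpha}$ is $(e^{i\beta}z,e^{i\beta'}z')$, where $\beta':=2\alpha+\beta$. Note the identity $a+d-2=bc-(a-1)(d-1)$. It shows that membership of $\mathcal B$ implies $|z|\lesssim1+(sY)^{-1}$, as well as
\begin{equation}\label{eq:three}
|\re(e^{i\beta}z)-2|\leq Y^{-2},\qquad|\re(e^{i\beta'}z')|\leq Y^{-1},\qquad|\im(e^{i\beta}z+e^{i\beta'}z')|\leq sY^{-1}.
\end{equation}
By the divisor bound in $\Z[i]$, each such $z$ arises from $\lessapprox1$ matrices $\gamma$.

Suppose $z'\neq0$, so that $|z'|$ is comparable to $|z|$. The second condition in \eqref{eq:three} confines $\beta'$ to a set of measure $O(1/(Y|z|))$. Hence
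\begin{equation}\label{eq:msup}
m_\gamma(\beta)\lesssim\frac1{Y|z|}\,1\big\{|\re(e^{i\beta}z)-2|\leq Y^{-2}\big\}.
\end{equation}
The first condition confines $\beta$ to an arc on which $\frac d{d\beta}\im(e^{i\beta}z)\geq1$. So for fixed $\beta'$, the third condition confines $\beta$ to a set of measure $O(s/Y)$. Hence
\begin{equation}\label{eq:mL1}
\|m_\gamma\|_1\lesssim\frac s{Y^2|z|}.
\end{equation}
For the four matrices with $z'=0$, the same argument gives $\|m_\gamma\|_1\lesssim s/Y$.

Summing over $z$ gives $\sum_\gamma\|m_\gamma\|_1\lessapprox s/Y+Y^{-3}$. The double integral in \eqref{eq:mgamma} is at most $|\Theta|\,\|m_\gamma\|_1$. This proves \eqref{eq:spacing2}.

\medskip\noindent\underline{Step 3: Lattice points in a strip.}
Fix a dyadic number $Z\geq1$, and consider the Gaussian integers with $Z\leq|z|<2Z$. Call $z$ \emph{exceptional} if $Z\leq Y^2$, or if there is a primitive $u\in\Z^2$ with
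\[
|u|\leq Y^2\quad\text{and}\quad\big||\det(u,z)|-2|u|\big|\leq3.
\]
There are $O(ZY^2)$ exceptional points. This is clear when $Z\leq Y^2$. Otherwise each $u$ accounts for $O(1)$ lines, each containing $O(Z/|u|)$ of the points, and $\sum_{0<|u|\leq Y^2}|u|^{-1}\lesssim Y^2$.

We claim that, for every $\beta$, the convex set
\[
\Sigma:=\{|z|\leq2Z:|\re(e^{i\beta}z)-2|\leq Y^{-2}\}
\]
contains $O(Z/Y^2)$ non-exceptional points. We may assume $Z>Y^2$. The area of $\Sigma$ is at most $8Z/Y^2$. So the claim holds unless the lattice points of $\Sigma$ form a progression with $n+1$ terms, where $n\geq4Z/Y^2$, and with a primitive step $u$.

In that case $n|u|\leq4Z$, so $|u|\leq Y^2$. Write $e^{i\beta}u=u_1+iu_2$. Then $n|u_1|\leq2Y^{-2}$, so $|u_1|\leq1/(2Z)$. Let $z$ be a term of the progression and write $e^{i\beta}z=z_1+iz_2$. Then
\[
|\det(u,z)|=|u_1z_2-u_2z_1|,\qquad|u_1z_2|\leq1,\qquad\big||u_2z_1|-2|u|\big|\leq|u|Y^{-2}+2|u_1|\leq2.
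\]
So every term with $Z\leq|z|<2Z$ is exceptional, and the claim follows.

\medskip\noindent\underline{Step 4: Conclusion.}
Split $\sum_\gamma m_\gamma=m'+m''$, where $m''$ collects the matrices with $z$ exceptional or $z'=0$. There are $O(\log T)$ relevant values of $Z$. By \eqref{eq:msup}, \eqref{eq:mL1} and Step 3,
\[
\|m'\|_\infty\lessapprox\max_Z\frac Z{Y^2}\cdot\frac1{YZ}=Y^{-3},\qquad\|m''\|_1\lessapprox\frac sY+\max_ZZY^2\cdot\frac s{Y^2Z}\lesssim s.
\]
The right side of \eqref{eq:mgamma} is at most $Y^3s^{-1}\big(\|m'\|_\infty|\Theta|^2+\|m''\|_1|\Theta|\big)$. This proves \eqref{eq:spacing1}.
\end{proof}

\section{Main estimates}
We now prove Proposition \ref{prop:N}. Put
\[
M_\sigma:=N\sigma^{1/2},\qquad V:=\sigma^{-1}Y^{1/2}=(TN)^{1/2}.
\]
The desired bound $T^{1/2}\sigma^{-1/4}$ equals $VM_\sigma^{-1/2}$. By \eqref{eq:sigma} we have $Y\geq\max\{1,M_\sigma^2\}$, so
\begin{equation}\label{eq:Ygain}
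Y^{-1/2}\leq Y^{-1/4}\leq M_\sigma^{-1/2}.
\end{equation}
In particular, the error $\sigma^{-1}=VY^{-1/2}$ in Lemma \ref{lem:rescale} is acceptable.

There are $O(\log T)$ values of $s$, so we may pigeonhole in the widths. Fix $s=\lambda\sigma$ with $\lambda\leq1$, fix $k$, and write $f^J_r:=f^{J,k}_r$. It remains to prove
\begin{equation}\label{eq:goal}
I_s:=\int_0^{2\pi}\sup_r\sum_{J\in\J_s}\cS f_r^J(g_JL_\theta)\,d\theta\lessapprox VM_\sigma^{-1/2}.
\end{equation}
Here $r$ ranges over $[1,2]$ in case (I), and $r=1$ in case (II). By (P3), $\#\J_s\lesssim\lambda/\sigma$.

\subsection{Contribution from small widths}
If $\lambda\leq M_\sigma^{-1/2}$, then \eqref{eq:trivial} gives $I_s\lessapprox(\lambda/\sigma)Y^{1/2}=\lambda V$. This proves \eqref{eq:goal}.

\subsection{Contribution from the remaining widths}
Now let $M_\sigma^{-1/2}<\lambda\leq1$. Then $M_\sigma>1$, and
\begin{equation}\label{eq:Ms}
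M_s=M_\sigma\lambda^{1/2}\geq M_\sigma^{3/4}\geq1,
\end{equation}
so the High and Low Lemmas apply.

In case (I), divide $[1,2]$ into $\lceil Y\rceil$ equal intervals $H$. Partition $[0,2\pi)$ into measurable sets $\Theta_H$ so that, for $\theta\in\Theta_H$, the supremum in \eqref{eq:goal} is attained in $H$. In case (II), use the single interval $H=[1,1+1/Y]$ and $\Theta_H=[0,2\pi)$. Write $w_{J,H}:=w_{J,\Theta_H}$.

By Lemma \ref{lem:constancy} and \eqref{eq:w},
\[
I_s\lesssim\sum_H\sum_{J\in\J_s}\sum_\alpha\frac1{|H|}\int_H\int_X\cS f^J_{\alpha,r}\;w_{J,H}\,dL\,dr.
\]
For each fixed $r$, apply \eqref{eq:hilo}, H\"older's inequality, and Lemmas \ref{lem:high} and \ref{lem:low}. Since $w_{J,H}$ is supported in $X_T$, this gives
\begin{equation}\label{eq:holder}
I_s\lessapprox\Big(\frac Y{M_s}\Big)^{1/2}\sum_{H,J}\|w_{J,H}\|_{4/3}+\Big(\frac Y{M_s^2}+Y^{1/2}\Big)^{1/2}\sum_{H,J}\|w_{J,H}\|_2.
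\end{equation}

In case (I), we use \eqref{eq:spacing1} together with $\sum_H|\Theta_H|=2\pi$ and $\sum_H|\Theta_H|^{1/2}\lesssim Y^{1/2}$. This gives
\[
\sum_H\Big(\sum_J\|w_{J,H}\|_2^2\Big)^{1/2}\lessapprox s^{-1/2}+Y^2.
\]
In case (II), \eqref{eq:spacing2} gives the bound $s^{-1/2}+Y$ for the same quantity. By \eqref{eq:Y} and $s\leq\sigma$, both bounds are $O(s^{-1/2})$. This is the reason for our choice of $\sigma$.

By Cauchy--Schwarz in $J$,
\[
\sum_{H,J}\|w_{J,H}\|_2\lessapprox(\lambda/\sigma)^{1/2}s^{-1/2}=\sigma^{-1}.
\]
We also have $\sum_{H,J}\|w_{J,H}\|_1=2\pi\,\#\J_s\lesssim\lambda\sigma^{-1}$. The inequality $\|w\|_{4/3}\leq\|w\|_1^{1/2}\|w\|_2^{1/2}$ and Cauchy--Schwarz then give
\[
\sum_{H,J}\|w_{J,H}\|_{4/3}\lessapprox\lambda^{1/2}\sigma^{-1}.
\]
Substituting into \eqref{eq:holder}, and using \eqref{eq:Ms} and \eqref{eq:Ygain}, we conclude that
\[
I_s\lessapprox V\big(\lambda^{1/4}M_\sigma^{-1/2}+M_s^{-1}+Y^{-1/4}\big)\lesssim VM_\sigma^{-1/2}.
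\]
This is \eqref{eq:goal}. Proposition \ref{prop:N} follows, and with it Theorems \ref{thm:main} and \ref{thm:fixed}. \qed

\end{document}
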